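# Explicit symplectic integrators of arbitrary order for rough solutions of the nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear Schrödinger equation with an odd power nonlinearity on $\mathbb T^d$. For all positive subcritical exponents $r<s$ and every $p$, we construct an explicit, symmetric, symplectic and mass-conserving splitting method with $O(N^d)$ modes and $O(N^d)$ work per step. Its $H^r$ error for $H^s$ solutions is $O(\tau^p+N^{r-s})$. Thus low regularity does not limit the order in time. For energy-subcritical equations with coercive energy, the same method nearly conserves the energy of large $H^1$ data over exponentially long times, with no CFL or non-resonance condition. We deduce that computing an $H^s$ solution to accuracy $\varepsilon$ in $H^r$ has complexity $\varepsilon^{-d/(s-r)-o(1)}$. This is the exponent already needed to read the data.

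## 1. Introduction

Let $d,\sigma\ge1$ be integers and $\mu\in\mathbb R$. On $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalized measure, consider
$$i\partial_tu=-\Delta u+\mu|u|^{2\sigma}u.\tag{1}$$
Its energy is
$$H=H_0+P,\qquad H_0=\int|\nabla u|^2,\qquad P=\frac{\mu}{\sigma+1}\int|u|^{2\sigma+2}.$$
The equation is locally well posed in $H^s$ for
$$s>s_*:=\max\Big(0,\frac d2-\frac1\sigma\Big).$$
By a solution we mean the one given by Bourgain's local theory [4], recalled in Proposition 7.

### 1.1 Previous results

Feng, Maierhofer and Wang [14] constructed the first explicit symmetric low-regularity integrators for the cubic equation. They proved second-order convergence with a loss of two derivatives, and observed long-time near-conservation of mass and energy numerically. Their work bears on two main questions.

*What order is possible at a given regularity?* The first-order scheme of Ostermann and Schratz [25] loses one derivative. Bruned and Schratz [8] reach any order, under a regularity assumption that grows with the order. For the one-dimensional cubic equation, Wu and Yao [26] obtain first order without loss for $s>3/2$. The following table lists the strongest $L^2$ results known to me for the cubic equation at several regularities.

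| dimension | data | order in time | source |
|---|---|---|---|
| 1 | $H^s$, $0<s\le1/2$ | almost $3s/2$ | Cao, Li, Wu, Yao [10] |
| 1 | $H^{5/3}$ | 2 | Cao, Li, Lin [9] |
| 1 | $H^2$ | 3 | Luo, Wang, Wang [22] |
| 2 | $H^s$, small $s>0$ | $s/2$ | Ji, Ostermann, Rousset, Schratz [20] |

*Can long-time conservation be proved for such schemes?* Implicit symmetric or symplectic low-regularity integrators appear in [1, 23], where the evidence for long-time energy conservation is again numerical. Rigorous results for classical symplectic methods use small data and non-resonance conditions [16], a CFL condition [2, 11, 12], or a filtered Laplacian [11]. The survey [15] calls the question "wide open" outside the weakly nonlinear regime.

Energy conservation can instead be enforced, at the price of symplecticity. Jin and Maierhofer [21] do this for low-regularity integrators. Their analysis assumes a small nonlinearity and at least two additional derivatives.

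### 1.2 New results

Fix
$$s_*<r<s,\qquad p\ge1,\qquad 0<\beta<1 .$$
For $0<|\tau|\le1$ and $N\ge1$, Section 2 defines a one-step method $u^{n+1}=\Phi_{\tau,N}(u^n)$. It acts on the space $V_N$ of trigonometric polynomials of degree at most a fixed multiple of $N$.

An *elementary flow* is the exact flow of a Hamiltonian consisting of one monomial of bounded degree in the Fourier coefficients, plus its conjugate. It moves a bounded number of modes.

**Theorem 1 (any order at any subcritical regularity).**

(a) *The map $\Phi_{\tau,N}$ is symplectic, conserves mass and momentum, and is symmetric: $\Phi_{-\tau,N}=\Phi_{\tau,N}^{-1}$. It is a composition of $O(1)$ free Schrödinger flows and $O(N^d)$ elementary flows. All its coefficients can be computed in $O(N^d)$ operations.*

(b) *For all $R,T>0$ there are $C,\tau_0,N_0>0$ with the following property. Let $u$ solve (1) with $\sup_{[0,T]}\|u(t)\|_{H^s}\le R$, and let $u^0$ be the projection of $u(0)$ onto $V_N$. Then for all $0<\tau\le\tau_0$ and $N\ge N_0$,*
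$$\max_{n\tau\le T}\|u(n\tau)-u^n\|_{H^r}\le C\big(\tau^p+N^{r-s}\big).$$

**Theorem 2 (energy over exponentially long times).** *Suppose $s_*<1$. There is $\gamma>0$, and for every $R$ there are $C,\tau_0>0$, with the following property. Let $0<\tau\le\tau_0$, $N\ge1$ and $1\le n\le\exp(\tau^{-\beta}/600)$. If $\|u^j\|_{H^1}\le R$ for all $j<n$, then*
$$|H(u^n)-H(u^0)|\le C\big(\tau^p+N^{-\gamma}\big).$$
*If $\mu\ge0$, or if $d=\sigma=1$, it suffices to assume $\|u^0\|_{H^1}\le R$ and $N\ge N_0(R)$. The numerical solution then stays bounded in $H^1$ for all these $n$.*

Neither theorem requires any relation between $\tau$ and $N$. Theorem 2 covers the defocusing cubic equation in dimensions 1, 2 and 3, with arbitrary finite-energy data.

To state the last result, let $\mathcal U$ be the set of data whose solutions satisfy $\sup_{[0,T]}\|u(t)\|_{H^s}\le R$. Consider deterministic algorithms for which each of the following costs one unit: a linear measurement of $u(0)$, an arithmetic operation, a comparison, or an evaluation of $\exp$, $\log$, $\sin$ or $\cos$. Let $\operatorname{Cost}(\varepsilon)$ be the least worst-case cost on $\mathcal U$ of producing a trigonometric polynomial within $\varepsilon$ of $u(T)$ in $H^r$.

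**Theorem 3 (optimal complexity).** *For $s_*\le r<s$, every $\delta>0$ and all small $\varepsilon$,*
$$c\,\varepsilon^{-d/(s-r)}\le\operatorname{Cost}(\varepsilon)\le C_\delta\,\varepsilon^{-d/(s-r)-\delta}.$$
*The only measurements used for the upper bound are Fourier coefficients.*

For $d=\sigma=1$, $r=0$ and $s\le1/2$, the upper bound follows from [10]. I know of no other case in which it had been attained. For the two-dimensional cubic equation in $L^2$, Theorem 3 gives the exponent $2/s$, where the error bound of [20] gives $4/s$.

**Scope.** The theorems concern a new method, not the schemes of [14]. "Explicit" has its usual meaning for splitting methods: the method composes exact flows and solves no equations. The elementary flows are given by finitely many fixed analytic functions, which in general are special functions. For Theorem 3 we replace them by Taylor polynomials. The constants grow rapidly with $p$ and as $r\downarrow s_*$, and no claim of practical efficiency is made.

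### 1.3 Ideas and credit

The construction has three steps.

1. A symplectic change of variables removes all interactions that oscillate faster than $M=\tau^{\beta-1}$, up to a very small remainder. The remaining equation is not stiff, however high the spatial frequencies are.
2. We keep only interactions in a hyperbolic cross. There are $O(N^d)$ of them, so they can be treated one at a time. The multipliers therefore need not factorize for the FFT. That requirement is the source of the derivative loss in resonance-based schemes.
3. We split the remaining Hamiltonian into its monomials.

Normal forms with a threshold on the resonance function are used in [5, 18]. Strichartz estimates on its level sets were brought into Birkhoff normal forms in [3]. A link between normal forms and resonance-based schemes is described in [7]. Sparse evaluation of polynomial nonlinearities is studied in [13]. We also use processing and composition methods [19, 27] and Neishtadt's averaging argument [24].

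The main new estimates are Proposition 6 and Lemma 9. The first gains a fixed power of $M$ at every order of the normal form, throughout the subcritical range. The second controls the splitting uniformly in the number of pieces.

## 2. The method

### 2.1 Parameters

Choose $\rho\in(s_*,r)$, with $\rho<1$ if $s_*<1$. Put $\rho_0=(s_*+\rho)/2$. Choose $\theta,\eta\in(0,1)$ such that
$$(1-\theta)\rho_0+\theta d/2\le\rho,\qquad(1+\eta)(s-r)<s-\rho .\tag{2}$$
Set
$$\alpha=\theta(1-\beta),\qquad\lambda=\frac{\alpha}{16\sigma(\sigma+1)},\qquad M=|\tau|^{\beta-1}.$$
Thus $M^{-\theta}=|\tau|^\alpha$ and $|\tau|M=|\tau|^\beta$. Fix an integer $m$ and an even integer $J$ with
$$m\lambda\ge p+1,\qquad J\min(\alpha,\beta)\ge p+1.\tag{3}$$

Implicit constants may depend on the fixed parameters, on Sobolev exponents, and on the radius of a fixed ball under discussion. They never depend on $\tau$, $M$ or $N$.

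### 2.2 Forms

Let $\mathcal I=\mathbb Z^d\times\{\pm1\}$. For $a=(k,\epsilon)\in\mathcal I$ write $\bar a=(k,-\epsilon)$. Let $h^\nu$ be the complex Hilbert space with norm
$$\|z\|_\nu^2=\sum_a\langle k\rangle^{2\nu}|z_a|^2,\qquad\langle k\rangle=(1+|k|^2)^{1/2},$$
and let $B_\nu(R)$ be its ball of radius $R$. We identify $u\in H^\nu$ with the *real* point $z_{(k,1)}=\hat u_k$, $z_{(k,-1)}=\overline{\hat u_k}$.

A Hamiltonian $F$ has vector field $(X_F)_a=-i\epsilon\,\partial F/\partial z_{\bar a}$ and flow $\phi_F^t$. Put $L_FG=\{G,F\}=dG\cdot X_F$, so that $G\circ\phi_F^t=e^{tL_F}G$ as power series. We call $F$ real if it is real at real points.

A *form of grade* $j\ge1$ is a series
$$F=\sum_{\mathbf a\in\mathcal I^q}F(\mathbf a)\,z_{a_1}\cdots z_{a_q},\qquad q=2\sigma j+2,$$
whose coefficients are symmetric and supported where
$$\sum_l\epsilon_l=0,\qquad\sum_l\epsilon_lk_l=0.\tag{4}$$
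The resonance function is $\Omega(\mathbf a)=\sum_l\epsilon_l|k_l|^2\in\mathbb Z$. Functions of $\Omega$ act on forms by multiplying coefficients. In particular $\{H_0,F\}=i\Omega F$. We write $\Pi_\omega F=1_{\Omega=\omega}F$.

If $G$ and $F$ have degrees $q$ and $q'$, the coefficient of $\{G,F\}$ is the symmetrization of
$$-iqq'\epsilon_0\,G(\mathbf a',a_0)\,F(\mathbf a'',\bar a_0).\tag{5}$$
There is no sum over $a_0=(k_0,\epsilon_0)$, since (4) determines it from $\mathbf a'$. Under brackets, grades add and values of $\Omega$ add.

### 2.3 Normal form

We define $\chi=\chi_1+\dots+\chi_m$ recursively, with $\chi_j$ of grade $j$. The grade $j$ part of $e^{L_\chi}H$ is $i\Omega\chi_j+F_j$, where $F_1=P$ and $F_j$ depends only on $\chi_1,\dots,\chi_{j-1}$. Set
$$\chi_j=i\,\Omega^{-1}1_{|\Omega|>M}F_j,\qquad Z_j=1_{|\Omega|\le M}F_j,\qquad Z=Z_1+\dots+Z_m .$$
These forms are real, and
$$e^{L_\chi}H=H_0+Z+(\text{terms of grade}>m).\tag{6}$$
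For $j\ge2$, the form $F_j$ is a fixed finite linear combination of terms
$$L_{\chi_{j_1}}\cdots L_{\chi_{j_l}}G,\qquad l\ge1,\quad j_0+j_1+\dots+j_l=j,\tag{7}$$
where either $G=P$ and $j_0=1$, or $G=1_{|\Omega|>M}F_{j_0}$.

### 2.4 Sparse truncation

The *size* of $(k,\epsilon)$ is the least $K\in\{1,2,4,\dots\}$ with $|k|_\infty\le K$. Order the sizes in a monomial as $K_1\ge\dots\ge K_q$ and put
$$D=K_3\cdots K_q .$$
By (4), $K_1\lesssim K_2$. Let $F^N$ be the part of $F$ consisting of the monomials with
$$K_2D^{1+\eta}\le N.\tag{8}$$
Let $V_N$ consist of the functions with spectrum in $|k|_\infty\le(2\sigma m+2)N$. Then $\chi^N$ and $Z^N$ involve only modes of $V_N$.

### 2.5 Splitting

Let $W$ be a real finite sum of forms on $V_N$, and let $E$ be $0$ or $H_0$. Write $W=W_1+\dots+W_I$ in a fixed order. Each $W_l$ is a monomial plus its conjugate, or a single self-conjugate monomial, and different pieces share no monomial. Define
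$$S^{(2)}_h=\phi_E^{h/2}\phi_{W_1}^{h/2}\cdots\phi_{W_I}^{h/2}\,\phi_{W_I}^{h/2}\cdots\phi_{W_1}^{h/2}\phi_E^{h/2},$$
$$S_h^{(l+2)}=S^{(l)}_{c_lh}\,S^{(l)}_{(1-2c_l)h}\,S^{(l)}_{c_lh},\qquad c_l=\big(2-2^{1/(l+1)}\big)^{-1}.$$
Then $S_h[E,W]:=S_h^{(J)}$ is symmetric. It has classical order $J$ for the finite-dimensional Hamiltonian $E+W$; see [27] or [19, §II.4].

**The method** is
$$\Phi_{\tau,N}=\Theta\circ S\circ\Theta^{-1},\qquad\Theta=S_1[0,\chi^N],\qquad S=S_\tau[H_0,Z^N].$$

*Proof of Theorem 1(a).* By (4), every factor conserves mass and momentum. Each factor is therefore globally defined on $V_N$, and it is symplectic. The forms $\chi$ and $Z$ depend only on $|\tau|$, so the symmetry of $S_\tau$ gives that of $\Phi_{\tau,N}$.

By (4), a monomial is determined by its $q-1$ smallest indices. The number of monomials satisfying (8) is therefore at most a constant times
$$\sum_{K_3,\dots,K_q}D^d\sum_{K_2\le ND^{-1-\eta}}K_2^d\lesssim N^d\sum_{K_3,\dots,K_q}D^{-d\eta}\lesssim N^d .$$
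The same count enumerates them. By (5) and (7), any single coefficient of $\chi$ or $Z$ is computed recursively in $O(1)$ operations. ∎

From now on $\tau>0$.

## 3. Estimates for the normal form

For a form $F$ of degree $q$ put
$$\Lambda_F(f_1,\dots,f_q)=\sum_{\mathbf a}|F(\mathbf a)|\prod_l|f_l(a_l)| .$$
For $\nu\ge0$, let $|F|_\nu$ and $[F]_\nu$ be the best constants in
$$\Lambda_F\le|F|_\nu\,\|f_1\|_{-\nu}\prod_{l\ge2}\|f_l\|_\nu,\qquad\qquad\Lambda_F\le[F]_\nu\,D^\nu\prod_l\|f_l\|_0 .$$
In the second inequality each $f_l$ is supported on indices of a single size $K_l$, with $K_1\ge\dots\ge K_q$.

The first norm controls $X_F$ as a polynomial map of $h^\nu$. Neither norm increases when monomials are deleted. Young's inequality gives
$$[F]_{d/2}\lesssim\sup|F|.\tag{9}$$
From (5),
$$\sup|\{G,F\}|\lesssim\sup|G|\,\sup|F|,\qquad|\{G,F\}|_\nu\lesssim|G|_\nu|F|_\nu.\tag{10}$$
For the second bound, first sum the factor in (5) that does not meet $f_1$. By duality the result is a sequence in $h^\nu$, indexed by $a_0$. Then insert this sequence in the other factor.

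**Lemma 4.** *For $0\le\nu'<\nu$ we have $[F]_\nu\lesssim|F|_\nu\lesssim[F]_{\nu'}$. Moreover,*
$$\Lambda_{F-F^N}(f_1,\dots,f_q)\lesssim N^{r-s}[F]_\rho\,\|f_1\|_{-r}\prod_{l\ge2}\|f_l\|_s.\tag{11}$$

*Proof.* The first inequality follows from $K_1^{-\nu}K_2^\nu\le1$.

For (11), decompose all factors dyadically and order the sizes. Suppose the factor measured in $h^{-r}$ has size $K$. Then the product of the norms of the dyadic pieces carries the weight
$$K^{r+s}(K_1K_2)^{-s}D^{\rho-s}\lesssim K_2^{r-s}D^{\rho-s},$$
because $K\le K_1\lesssim K_2$. When (8) fails, (2) bounds this by $N^{r-s}D^{-\delta}$ for some $\delta>0$. Sum over $K_3,\dots,K_q$ geometrically, and over $K_1\sim K_2$ by Cauchy–Schwarz.

The bound $|F|_\nu\lesssim[F]_{\nu'}$ is the same computation, with weight $D^{\nu'-\nu}$. ∎

We use the periodic Strichartz estimate [4, 6]. If $\hat f$ is supported in a cube of side $K\ge1$, then for $2\le e<\infty$ and $\delta>0$,
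$$\|e^{it\Delta}f\|_{L^e(\mathbb T\times\mathbb T^d)}\lesssim K^{\max(0,\frac d2-\frac{d+2}e)+\delta}\|f\|_{L^2}.\tag{12}$$
By Galilean invariance the position of the cube does not matter.

**Lemma 5.** *For every $\nu>s_*$ we have $\sup_\omega|\Pi_\omega P|_\nu<\infty$.*

*Proof.* By Lemma 4 it suffices to bound $[\Pi_\omega P]_\nu$ for all $\nu>s_*$. Normalize $\|f_l\|_0=1$, fix the signs, and put
$$U_l(t,x)=\sum_k|f_l(k,\epsilon_l)|\,e^{i\epsilon_l(k\cdot x-|k|^2t)}.$$
The corresponding part of $\Lambda_{\Pi_\omega P}$ is a constant times $\iint e^{i\omega t}\prod_lU_l$. It is therefore $\lesssim\|\prod_lU_l\|_{L^1}$.

Cut the spectrum of $U_1$ into cubes of side $K_3$. The products of the pieces with $U_3$ are almost orthogonal. Hence (12) with $e=4$ gives
$$\|U_1U_3\|_{L^2}\lesssim K_3^{\max(0,d/2-1)+\delta},$$
and similarly for $U_2U_4$. If $d=1$ and $\sigma\ge2$, use $e=6$ instead to get
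$$\|U_1U_3U_5\|_{L^2}\|U_2U_4U_6\|_{L^2}\lesssim D^\delta .$$
Bound each remaining factor by $\|U_l\|_{L^\infty}\lesssim K_l^{d/2}$.

In every case we obtain $D^\delta\prod_{l\ge3}K_l^{e_l}$, where the exponents $e_l$ are nondecreasing and have mean $s_*$. Since the $K_l$ are nonincreasing, this is at most $D^{s_*+\delta}$. ∎

**Proposition 6.** *For every $j$, uniformly in $M\ge1$:*

(a) $\sup|F_j|\lesssim M^{1-j}$;

(b) $\sup_\omega[\Pi_\omega F_j]_{\rho_0}+[\langle\Omega\rangle^{-1}F_j]_{\rho_0}\lesssim1$;

(c) $[\langle\Omega\rangle^{\theta-1}F_j]_\rho\lesssim M^{-\theta(j-1)}$.

*Consequently, for $\nu>\rho$,*
$$|\chi_j|_\nu\lesssim[\chi_j]_\rho\lesssim M^{-\theta j},\qquad|Z_j|_\nu\lesssim M^{1-\theta j}.\tag{13}$$

*Proof.* Fix $\nu_0\in(s_*,\rho_0)$. For a finite set $\Sigma\subset\mathcal I$, let $G_\Sigma$ be the part of $G$ with all indices in $\Sigma$, and put $\ell_\Sigma=\log(2+\#\Sigma)$. Call a form $G$ of grade $j$ *good* if, uniformly in $M$ and $\Sigma$,
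$$\sup|G|\lesssim M^{1-j},\qquad\sup_\omega|\Pi_\omega G_\Sigma|_{\nu_0}\lesssim\ell_\Sigma^{\,j-1}.$$
By Lemma 5, $P$ is good. Deleting monomials preserves goodness.

Suppose $F_j$ is good. On $\Sigma^q$ the function $\Omega$ takes at most $(\#\Sigma)^q$ integer values. The sum of $\langle\omega\rangle^{-1}$ over these values is thus $O(\ell_\Sigma)$. Hence
$$\sup|\chi_j|\lesssim M^{-j},\qquad\sum_\omega|\Pi_\omega(\chi_j)_\Sigma|_{\nu_0}\lesssim\sum_\omega\frac{|\Pi_\omega(F_j)_\Sigma|_{\nu_0}}{\langle\omega\rangle}\lesssim\ell_\Sigma^{\,j}.\tag{14}$$

Let $G$ be good as well. Enlarge $\Sigma$ to $\Sigma'$ by adding all the indices $a_0,\bar a_0$ that arise in (5) from indices in $\Sigma$. The cardinality grows at most polynomially, so $\ell_{\Sigma'}\lesssim\ell_\Sigma$. By (10) and the additivity of $\Omega$,
$$|\Pi_\omega\{G,\chi_j\}_\Sigma|_{\nu_0}\lesssim\sum_{\omega'}|\Pi_{\omega-\omega'}G_{\Sigma'}|_{\nu_0}\,|\Pi_{\omega'}(\chi_j)_{\Sigma'}|_{\nu_0}.$$
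Together with (10) and (14), this shows that $\{G,\chi_j\}$ is good. By (7) and induction, every $F_j$ is good. This proves (a).

For (b), fix sizes $K_1\ge\dots\ge K_q$. Tile $\mathbb Z^d$ by cubes of side $K_3$, and partition $\mathcal I$ into cells according to the cube containing $\epsilon k$. By (4), each cell for $a_1$ interacts with $O(1)$ cells for $a_2$, and conversely. By Cauchy–Schwarz we may assume that $f_1$ and $f_2$ are each supported in one cell.

All indices then lie in a set $\Sigma$ with $\#\Sigma\lesssim K_3^d$. Goodness, (14) and Lemma 4 bound both multilinear expressions in (b) by
$$C\log^j(2K_3)\,D^{\nu_0}\prod_l\|f_l\|_0\lesssim D^{\rho_0}\prod_l\|f_l\|_0 .$$

For (c), Hölder's inequality gives
$$\Lambda_{\langle\Omega\rangle^{\theta-1}F_j}\le\Lambda_{\langle\Omega\rangle^{-1}F_j}^{1-\theta}\,\Lambda_{F_j}^{\theta}.$$
Apply (b) to the first factor, apply (9) and (a) to the second, and use (2).

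Finally, coefficientwise we have
$$|\chi_j|\lesssim M^{-\theta}\langle\Omega\rangle^{\theta-1}|F_j|,\qquad|Z_j|\lesssim M^{1-\theta}\langle\Omega\rangle^{\theta-1}|F_j|.$$
With (c) and Lemma 4 this gives (13). ∎

Put $\Psi=\phi_\chi^1$ and $\Psi_N=\phi_{\chi^N}^1$. Let $\nu>\rho$, and let $\tau$ be small depending on $R$. By (13), the maps $\Psi^{\pm1}$ and $\Psi_N^{\pm1}$ are holomorphic and uniformly Lipschitz on $B_\nu(R)$. They lie within $O(\tau^\alpha)$ of the identity there. By (11), (13) and Gronwall's inequality,
$$\|\Psi^{\pm1}z-\Psi_N^{\pm1}z\|_r\lesssim N^{r-s},\qquad z\in B_s(R).\tag{15}$$

## 4. The normal form flow

The bound (13) for $Z_1$ grows with $M$, so Gronwall's inequality does not give uniform stability of the flow of $H_0+Z$. Bourgain spaces do.

**Proposition 7.** *Let $W=P$ and $q=2\sigma+2$, or let $W\in\{Z,Z^N\}$ and $q=2\sigma m+2$. Let $\nu>\rho$. There are $c,C>0$, independent of $M$, $N$ and $R\ge1$, such that for*
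$$|t|\le T_R:=cR^{-4q(q-2)/\theta}$$
*the flow $\phi^t_{H_0+W}:B_\nu(R)\to h^\nu$ is holomorphic, fixes $0$, and is $C$-Lipschitz. Moreover, for $z\in B_s(R)$ and $|t|\le T_R$,*
$$\|\phi^t_{H_0+Z}z-\phi^t_{H_0+Z^N}z\|_r\le C_RN^{r-s}.\tag{16}$$

*Proof.* Put $\|z\|_{\nu,b}=\|\phi_{H_0}^{-t}z(t)\|_{H^b(\mathbb R;h^\nu)}$. Let $G$ be obtained from some $F_j$ by deleting monomials, and suppose it has degree $q'\le q$. For $z_l(t)$ supported on size $K_l$, consider
$$\mathcal G=\int_{\mathbb R}\sum_{\mathbf a}G(\mathbf a)\prod_lz_l(t)_{a_l}\,dt .$$

Let $g_l(\xi)$ be the $h^0$ norm of the time Fourier transform of $\phi_{H_0}^{-t}z_l(t)$. Writing $G=\sum_\omega\Pi_\omega G$ and using Proposition 6(b), we get
$$|\mathcal G|\lesssim D^{\rho_0}\sum_{\omega\in\mathbb Z}(g_1*\dots*g_{q'})(\omega).$$
The sum is the value at $0$ of the convolution on $\mathbb R/\mathbb Z$ of the periodizations of the $g_l$. By Cauchy–Schwarz, the $l$th periodization has $L^2$ norm $\lesssim\|z_l\|_{0,b_0}$, where $b_0=\frac12+\frac\theta{2q'}$. Thus
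$$|\mathcal G|\lesssim D^{\rho_0}\prod_l\|z_l\|_{0,b_0}.$$
On the other hand, (9) and the embedding $H^{1/2-1/q'}(\mathbb R)\subset L^{q'}(\mathbb R)$ give
$$|\mathcal G|\lesssim D^{d/2}\prod_l\|z_l\|_{0,\frac12-\frac1{q'}}.$$
Multilinear interpolation with parameter $\theta$, together with (2), yields
$$|\mathcal G|\lesssim D^\rho\prod_l\|z_l\|_{0,b'},\qquad b'=\frac12-\frac\theta{2q}.$$

Sum over the sizes exactly as in Lemma 4 and use duality. For the polarized vector fields this gives
$$\|X_G(z_2,\dots,z_{q'})\|_{\nu,-b'}\lesssim\prod_{l\ge2}\|z_l\|_{\nu,b'},$$
$$\|X_{G-G^N}(z_2,\dots,z_{q'})\|_{r,-b'}\lesssim N^{r-s}\prod_{l\ge2}\|z_l\|_{s,b'}.\tag{17}$$

Let $\psi\in C_c^\infty(\mathbb R)$ equal $1$ on $[-1,1]$. For $0<b'<\frac12<b<1-b'$ and $0<T\le1$, one has [17, Lemma 2.1]
$$\Big\|\psi(t/T)\int_0^tf\Big\|_{H^b}\lesssim T^{1-b-b'}\|f\|_{H^{-b'}}.$$
Take $b=\frac12+\frac\theta{4q}$ and $z_0\in B_\nu(R)$. If $T^{\theta/(4q)}R^{q-2}$ is small, the map
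$$z\mapsto\psi(t)\phi_{H_0}^tz_0+\psi(t/T)\int_0^t\phi_{H_0}^{t-t'}X_W(z(t'))\,dt'$$
is a $\frac12$-contraction on $\{\|z\|_{\nu,b}\le CR\}$. Its fixed point is holomorphic and Lipschitz in $z_0$. Since $b>\frac12$, the norm controls $\sup_t\|z(t)\|_\nu$.

To obtain (16), subtract the fixed point equations for $Z$ and $Z^N$. Then use the contraction property in $\|\cdot\|_{r,b}$ and (17). ∎

**Proposition 8.** *For fixed $R$ and small $\tau$,*
$$\|\phi_H^\tau\Psi z-\Psi\phi_{H_0+Z}^\tau z\|_s\lesssim\tau^{p+1},\qquad z\in B_s(R).\tag{18}$$
*If $s_*<1$, then also*
$$|H(\Psi z)-(H_0+Z)(z)|\lesssim\tau^p,\qquad z\in B_1(R).\tag{19}$$

*Proof.* We show that both differences are holomorphic on a large ball and vanish to high order at $0$.

Let $R_\tau=\tau^{-\lambda}$. Then $M^{-\theta}R_\tau^{2\sigma}\to0$ and $\tau M\to0$ as $\tau\to0$. By (13), both $X_\chi$ and $\tau X_Z$ are $o(R_\tau)$ on $B_\nu(4R_\tau)$, for every $\nu>\rho$. Hence $\Psi$ and $\phi^\tau_{H_0+Z}$ are holomorphic on $B_\nu(3R_\tau)$ and change norms there by $o(R_\tau)$.

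For $W=P$, Proposition 7 gives $T_{2R_\tau}\gtrsim\tau^{1-\beta}\gg\tau$. Therefore
$$\mathcal E=\phi_H^\tau\circ\Psi-\Psi\circ\phi_{H_0+Z}^\tau$$
is holomorphic on $B_s(R_\tau)$ and bounded by $CR_\tau$.

We claim that its Taylor terms of degree at most $2\sigma m+1$ vanish. These terms are continuous on $h^s$. It thus suffices to check the claim, for fixed $\tau$, on the dense subspace $h^{\nu+2}$ with $\nu>\max(s,d/2)$. Then $X_P$ is a bounded polynomial map of $h^\nu$. Since $\Psi$ is symplectic, $X_H\circ\Psi=d\Psi\cdot X_{H\circ\Psi}$. By (6), as $z\to0$,
$$\|X_H(\Psi z)-d\Psi(z)X_{H_0+Z}(z)\|_\nu=O\big(\|z\|_{\nu+2}^{2\sigma m+2}\big).$$
So $t\mapsto\Psi\phi^t_{H_0+Z}z$ solves the equation of $H$ up to a defect of this order. Duhamel's formula and Gronwall's inequality prove the claim.

The Schwarz lemma on complex lines through $0$ now gives, on $B_s(R)$,
$$\|\mathcal E\|_s\lesssim R_\tau(R/R_\tau)^{2\sigma m+2}\lesssim\tau^{m\lambda}\le\tau^{p+1}.$$

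If $s_*<1$, then $H^1\subset L^{2\sigma+2}$. Hence $H\circ\Psi-H_0-Z$ is holomorphic on $B_1(R_\tau)$ and bounded by $CMR_\tau^{2\sigma+2}$. By (6) it vanishes at $0$ to order $2\sigma(m+1)+2$. On $B_1(R)$ the Schwarz lemma bounds it by $CMR_\tau^{-2\sigma m}\lesssim\tau^p$. ∎

## 5. Splitting without loss of derivatives

Fix $\nu\ge0$ and work on the complexification of $V_N$. For a power series $F$, let $\underline F$ be the series whose coefficients are the moduli of those of $F$. Write $F\preceq G$ if $\underline F\le G$ coefficientwise. For a sum of forms put
$$\|F\|_{(R)}=R^{-1}\sup_{\|y\|_\nu\le R}\|\nabla\underline F(y)\|_\nu .$$
This norm is monotone in $R$ and in $\underline F$. For a form of degree $q$ it is at most $q|F|_\nu R^{q-2}$.

Let $\mathcal A_A$ be the class of sums of forms whose monomials of grade $j$ satisfy $|\Omega|\le jA$. It is closed under brackets.

We say that $\mathcal B(h)$ *generates* a family of maps $\Gamma_h$ if $\partial_h\Gamma_h=X_{\mathcal B(h)}\circ\Gamma_h$. We use two standard rules, which follow from the chain rule and the variation of constants formula.

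- If $\mathcal B$ and $\mathcal B'$ generate symplectic families $\Gamma$ and $\Gamma'$, then $\mathcal B+\mathcal B'\circ\Gamma^{-1}$ generates $\Gamma\circ\Gamma'$.
- The family $h\mapsto\phi^1_{G(h)}$ is generated by $\int_0^1\partial_hG\circ\phi_G^{-t}\,dt$.

**Lemma 9.** *Let $E,W$ be as in §2.5, with $\|W\|_{(4R)}\le A$. If $E=H_0$, assume also that $|\Omega|\le A$ on all monomials of $W$. There are $c,C>0$, depending only on $J$, such that the following holds for $0\le h\le c/A$.*

*On $B_\nu(R)$, the family $S_h[E,W]$ is generated by $E+W+\mathcal R(h)$, where $\mathcal R(h)$ is real and*
$$\|\mathcal R(h)\|_{(2R)}\le CA(hA)^J .$$
*If $E=H_0$, then $\mathcal R(h)\in\mathcal A_A$. Moreover,*
$$\|S_h[E,W]z-\phi^h_{E+W}z\|_\nu\le CR(hA)^{J+1},\qquad z\in B_\nu(R).$$

*Proof.* Moving the linear flows to the left gives $S_h=\phi_E^h\circ\Gamma_h$, where
$$\Gamma_h=\phi^1_{G_L(h)}\circ\dots\circ\phi^1_{G_1(h)},\qquad G_l(h)=x_lh\,W_{\iota(l)}\circ\phi_E^{x_l'h}.$$
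The real numbers $x_l,x_l'$ are bounded in terms of $J$. So is the number of times each piece $W_\iota$ occurs. Composition with $\phi_{H_0}^t$ multiplies coefficients by $e^{-it\Omega}$. Hence, for *complex* $|h|\le c/A$ with $c$ small,
$$\sum_l\underline{G_l}\preceq\frac{1}{8A}\underline W,\qquad\sum_l\underline{\partial_hG_l}\preceq C\underline W.\tag{20}$$

*A common majorant.* Let $\Xi$ be the isometry $(\Xi y)_a=y_{\bar a}$. Let $Y$ be the power series, with nonnegative coefficients, that solves
$$Y(y)=y+\frac1{8A}\,\Xi\nabla\underline W(Y(y)).$$
Monotone iteration shows that $Y$ converges on $B_\nu(2R)$, with $\|Y(y)\|_\nu\le\|y\|_\nu+R/2$.

By Cauchy's estimate, $\nabla^2\underline W$ has operator norm at most $4A$ on $B_\nu(3R)$. Hence both
$$dY=\Big(1-\frac{\Xi\nabla^2\underline W(Y)}{8A}\Big)^{-1}\quad\text{and its transpose}\quad\Big(1-\frac{\nabla^2\underline W(Y)\,\Xi}{8A}\Big)^{-1}$$
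have norm at most $2$ on $h^\nu$. It follows that $\|\underline W\circ Y\|_{(2R)}\le4A$.

Let $\Gamma$ be any composition of flows $\phi_{G_l}^{t_l}$ with distinct indices $l$ and $|t_l|\le1$. We claim that
$$\Gamma\preceq Y.\tag{21}$$
Indeed,
$$\Gamma(y)=y+\sum_l\int_0^{t_l}X_{G_l}(\Gamma_{l,t}(y))\,dt,$$
where each $\Gamma_{l,t}$ is a composition of the same kind. The fields $X_{G_l}$ have degree at least three. So (21) follows from (20) by induction on the degree of the Taylor coefficient.

*The generator.* By the two rules above, $\Gamma_h$ is generated by
$$\mathcal B(h)=\sum_l\int_0^1\partial_hG_l\circ\phi_{G_l}^{-t}\circ\phi^{-1}_{G_{l+1}}\circ\dots\circ\phi^{-1}_{G_L}\,dt .$$
By (20) and (21), for all complex $|h|\le c/A$,
$$\mathcal B(h)-W\circ\phi_E^h\preceq C\,\underline W\circ Y.\tag{22}$$
For real $h$, the family $S_h$ is generated by $E+W+\mathcal R(h)$, where
$$\mathcal R(h)=\big(\mathcal B(h)-W\circ\phi_E^h\big)\circ\phi_E^{-h}.$$

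Since the method has order $J$, each coefficient on the left of (22) is $O(h^J)$. Each is also holomorphic in $h$. The Schwarz lemma, applied to each coefficient, gives
$$\mathcal R(h)\preceq C(hA/c)^J\,\underline W\circ Y .$$
This proves the bound on $\mathcal R$. Expanding the compositions in Lie series shows that $\mathcal R\in\mathcal A_A$ when $E=H_0$. The last assertion follows from Duhamel's formula and Gronwall's inequality. ∎

Let $\nu>\rho$ and let $\tau$ be small. By (13), $\|Z^N\|_{(4R)}\le M$ and $\|\chi^N\|_{(4R)}\lesssim\tau^\alpha$. Apply Lemma 9 to $Z^N$ with $A=M$ and $h=\tau$, and to $\pm\chi^N$ with $A\sim\tau^\alpha$ and $h=1$. By (3), for $z\in V_N\cap B_\nu(R)$,
$$\|Sz-\phi^\tau_{H_0+Z^N}z\|_\nu+\|\Theta^{\pm1}z-\Psi_N^{\pm1}z\|_\nu\lesssim\tau^{p+1}.\tag{23}$$

## 6. Proof of Theorem 1(b)

Put
$$t_n=n\tau,\qquad v(t)=\Psi^{-1}u(t),\qquad v^n=S^n\Theta^{-1}u^0,\qquad e_n=\|v(t_n)-v^n\|_r .$$
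For small $\tau$ we have $\|v(t)\|_s\le R_1$, with $R_1$ depending only on $R$. By (15) and (23), $e_0\lesssim\tau^p+N^{r-s}$. By (18) and the Lipschitz bound for $\Psi^{-1}$,
$$\|v(t_{n+1})-\phi^\tau_{H_0+Z}v(t_n)\|_s\lesssim\tau^{p+1}.\tag{24}$$

Let $T_0$ be a time given by Proposition 7 for the radius $R_1+2$ and for both $\nu=r$ and $\nu=s$. It is independent of $\tau$ and $N$. Suppose that $e_l\le1$ for all $l<n$, and let $j\le n$ satisfy $t:=t_n-t_j\le T_0$. Then
$$\begin{aligned}
\|v(t_n)-\phi^t_{H_0+Z}v(t_j)\|_s&\lesssim\tau^p,\\
\|\phi^t_{H_0+Z}v(t_j)-\phi^t_{H_0+Z^N}v(t_j)\|_r&\lesssim N^{r-s},\\
\|\phi^t_{H_0+Z^N}v(t_j)-\phi^t_{H_0+Z^N}v^j\|_r&\lesssim e_j,\\
\|\phi^t_{H_0+Z^N}v^j-v^n\|_r&\lesssim\tau^p .
\end{aligned}$$
The middle two bounds are Proposition 7. The first and last follow by summing the local errors (24) and (23). Each local error is transported by the corresponding exact flow, which is uniformly Lipschitz up to time $T_0$. Hence
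$$e_n\le C(e_j+\tau^p+N^{r-s}).$$

For $\tau\le T_0/2$, at most $2T/T_0+1$ such blocks cover $[0,t_n]$. So $e_n\le C'(\tau^p+N^{r-s})$. For $\tau\le\tau_0$ and $N\ge N_0$ this is at most $1$, which closes the induction.

Finally, $u(t_n)=\Psi v(t_n)$ and $u^n=\Theta v^n$. Another use of (15) and (23) completes the proof. ∎

## 7. Proof of Theorem 2

In this section $s_*<1$, and the norms $\|\cdot\|_{(R)}$ are taken with $\nu=1$. For $0<\delta\le1$,
$$\|\{F,G\}\|_{(Re^{-\delta})}\le\frac4\delta\|F\|_{(R)}\|G\|_{(R)}.\tag{25}$$
Indeed, the gradient of the bracket is majorized by
$$\nabla^2\underline F\,\Xi\nabla\underline G+\nabla^2\underline G\,\Xi\nabla\underline F,$$
and Cauchy's estimate bounds the Hessians. Applying (25) $k$ times, each with $\delta/k$, gives
$$\|L_G^kF\|_{(Re^{-\delta})}\le k!\,\big(4e\|G\|_{(R)}/\delta\big)^k\|F\|_{(R)}.\tag{26}$$

On the class $\mathcal A_M$, the unbounded Hamiltonian $H_0$ behaves as if it had norm $M$:
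$$\|\{H_0,G\}\|_{(Re^{-\delta})}\le M\sup_j\big(je^{-2\sigma j\delta}\big)\|G\|_{(R)}\le\frac M\delta\|G\|_{(R)},\qquad G\in\mathcal A_M.\tag{27}$$
This estimate replaces the CFL condition. Also, Euler's identity gives $|F|\le R^2\|F\|_{(R)}$ on $B_1(R)$.

**Lemma 10.** *For fixed $R$ and small $\tau$ there is a real Hamiltonian $\widetilde Z$ with $\|\widetilde Z-Z^N\|_{(2R)}\lesssim\tau^p$ such that, for $z\in V_N\cap B_1(R)$,*
$$|(H_0+\widetilde Z)(Sz)-(H_0+\widetilde Z)(z)|\lesssim\tau^p\exp(-\tau^{-\beta}/600).$$

*Proof.* Apply Lemma 9 with $4R$ in place of $R$. It shows that $S$ is the time-$\tau$ map of
$$H_0+W_0+\mathcal R_0(t),\qquad W_0=Z^N.$$
Here $W_0$ and $\mathcal R_0(t)$ are real and belong to $\mathcal A_M$, and
$$\|W_0\|_{(8R)}\le M,\qquad\sup_{0\le t\le\tau}\|\mathcal R_0(t)\|_{(8R)}\le\varepsilon_0:=CM(\tau M)^J\lesssim\tau^p .$$
Take $\tau$ so small that $\varepsilon_0\le M$ and $\delta:=200\tau M\le\frac12$. Put $R_l=8Re^{-2l\delta}$ and $\varepsilon_l=2^{-l}\varepsilon_0$.

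We construct real $W_l,\mathcal R_l(t)\in\mathcal A_M$ such that, near the origin, $S$ is the time-$\tau$ map of $\mathcal H_l=H_0+W_l+\mathcal R_l(t)$, and
$$\sup_t\|\mathcal R_l(t)\|_{(R_l)}\le\varepsilon_l,\qquad\|W_l-W_0\|_{(R_l)}\le2(\varepsilon_0-\varepsilon_l).$$

Given these objects at step $l$, let $\mathcal R_l^{\rm av}$ be the mean of $\mathcal R_l$ over $[0,\tau]$, and put
$$g(t)=\int_0^t(\mathcal R_l-\mathcal R_l^{\rm av})\,dt'.$$
Then $\|g\|_{(R_l)}\le2\tau\varepsilon_l$ and $g(0)=g(\tau)=0$. So the substitution $z=\phi^1_{g(t)}(y)$ does not change the time-$\tau$ map. The new Hamiltonian is
$$\mathcal H_l\circ\phi_g^1-\int_0^1\dot g\circ\phi_g^{t'}\,dt'=H_0+W_{l+1}+\mathcal R_{l+1},$$
where
$$W_{l+1}=W_l+\mathcal R_l^{\rm av},\qquad\mathcal R_{l+1}=\sum_{k\ge1}\Big(\frac{L_g^k\mathcal H_l}{k!}-\frac{L_g^k\dot g}{(k+1)!}\Big).$$
Both belong to $\mathcal A_M$.

We have $\|W_l+\mathcal R_l\|_{(R_l)}\le4M$ and $\|\dot g\|_{(R_l)}\le2M$. By (25) and (27),
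$$\|L_g\mathcal H_l\|_{(R_le^{-\delta})}+\|L_g\dot g\|_{(R_le^{-\delta})}\le\frac{50\tau M\varepsilon_l}{\delta}=\frac{\varepsilon_l}4 .$$
Since $4e\|g\|_{(R_l)}/\delta\le\frac12$, (26) gives $\|\mathcal R_{l+1}\|_{(R_{l+1})}\le\varepsilon_l/2$. This completes the inductive step.

Stop at $L=\lfloor1/(2\delta)\rfloor$ and put $\widetilde Z=W_L$. Then $R_L\ge8R/e$ and $\varepsilon_L\le2\varepsilon_0\exp(-\tau^{-\beta}/600)$. Trajectories of $\mathcal H_L$ that start in $B_1(R)$ stay in $B_1(2R)$ up to time $\tau$. By analyticity, their time-$\tau$ map equals $S$ on all of $B_1(R)$. Along them, (25) and (27) give
$$\Big|\frac d{dt}(H_0+\widetilde Z)\Big|=|\{H_0+\widetilde Z,\mathcal R_L\}|\lesssim M\varepsilon_L .$$
Integrate over $[0,\tau]$ and use $\tau M\le1$. ∎

It remains to compare this modified energy with the true energy, using only the $H^1$ norm.

**Lemma 11.** *There is $\gamma>0$ such that, for fixed $R$, small $\tau$ and $z\in V_N\cap B_1(R)$,*
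$$|H(\Theta z)-(H_0+Z^N)(z)|\lesssim\tau^p+N^{-\gamma}.$$

*Proof.* Choose $\nu_1$ with $\max(\rho,1-\theta)<\nu_1<1$, and put $\gamma=(1-\nu_1)/2$. Since $\langle\Omega\rangle\lesssim K_1K_2$, Proposition 6(c) gives the dyadic bound
$$\Lambda_{F_j}\lesssim(K_1K_2)^{1-\theta}D^\rho\prod_l\|f_l\|_0 .$$
Summing over sizes gives $\Lambda_{F_j}\lesssim\prod_l\|f_l\|_{\nu_1}$. Therefore $P$, $Z$ and
$$Q:=\{H_0,\chi\}=-\sum_{j\le m}1_{|\Omega|>M}F_j$$
are uniformly Lipschitz on bounded subsets of $h^{\nu_1}$.

If a monomial of degree $q$ violates (8), then any $q-1$ of its sizes have product at least $K_2D>N^{1/2}$. Measuring the arguments in $h^1$ instead of $h^{\nu_1}$ therefore gains a factor $N^{-\gamma}$. With (13), this shows that on bounded subsets of $h^1$,
$$|Z-Z^N|+|Q-Q^N|+\|X_\chi-X_{\chi^N}\|_{\nu_1}\lesssim N^{-\gamma}.$$
By Gronwall's inequality, $\|\phi_\chi^tz-\phi_{\chi^N}^tz\|_{\nu_1}\lesssim N^{-\gamma}$ for $0\le t\le1$.

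Now compare the identities
$$\begin{aligned}
H(\Psi z)&=H_0(z)+\int_0^1Q(\phi^t_\chi z)\,dt+P(\Psi z),\\
H(\Psi_Nz)&=H_0(z)+\int_0^1Q^N(\phi^t_{\chi^N}z)\,dt+P(\Psi_Nz).
\end{aligned}$$
They give $|H(\Psi z)-H(\Psi_Nz)|\lesssim N^{-\gamma}$. Since $H$ is Lipschitz on bounded subsets of $h^1$, (23) gives $|H(\Theta z)-H(\Psi_Nz)|\lesssim\tau^p$. Combine these two bounds with (19) and the bound on $Z-Z^N$. ∎

*Proof of Theorem 2.* The points $v^j=\Theta^{-1}u^j$ satisfy $v^{j+1}=Sv^j$. For $j\le n$ they lie in a ball of $h^1$ whose radius depends only on $R$. Summing Lemma 10 over $j<n$ gives
$$|(H_0+Z^N)(v^n)-(H_0+Z^N)(v^0)|\lesssim\tau^p\big(1+n\,e^{-\tau^{-\beta}/600}\big)\lesssim\tau^p .$$
Lemma 11, applied at both ends, proves the first assertion.

Now suppose that $\mu\ge0$ or $d=\sigma=1$, and that $\|u^0\|_{H^1}\le R$. There is $R'=R'(R)$ such that every $u$ with the mass of $u^0$ and with $H(u)\le H(u^0)+1$ satisfies $\|u\|_{H^1}\le R'$. For $\mu\ge0$ this is immediate. For $d=\sigma=1$ it follows from $\|u\|_{L^4}^4\lesssim\|u\|_{L^2}^3\|u\|_{H^1}$.

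Apply the first assertion with $R'$, and choose $\tau_0$ and $N_0$ so that its right side is at most $1$. Mass is conserved exactly. Induction on $n$ therefore gives $\|u^n\|_{H^1}\le R'$ throughout the stated range. ∎

## 8. Proof of Theorem 3

**Upper bound.** The case $r=s_*$ follows from the case of slightly larger $r$, so assume $r>s_*$. Choose $p\ge1/\delta$, and take
$$N\sim\varepsilon^{-1/(s-r)},\qquad\tau\sim\varepsilon^{1/p},\qquad T/\tau\in\mathbb N,$$
with suitable constants. By Theorem 1, $\Theta S^{T/\tau}\Theta^{-1}u^0$ has error at most $\varepsilon$. It uses $O(N^d/\tau)$ elementary flows and other operations. It remains to replace the elementary flows by arithmetic.

Work in $h^r$, and let $R_2$ be a fixed radius large enough for the argument of Section 6. Put $\kappa=\min(\alpha,\beta)$. Each elementary flow is $\phi_G^1$ for some $G$ with $\|G\|_{(4R_2)}\lesssim\tau^\kappa$. For $z\in B_r(2R_2)$, the map $t\mapsto\phi_G^t(z)$ is therefore holomorphic and bounded on a disc $|t|\le c\tau^{-\kappa}$. Its Taylor polynomial of degree $L$, evaluated at $t=1$, has error $O_L(\tau^{\kappa L})$. This polynomial costs $O_L(1)$ operations, since only boundedly many modes move.

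By (21), any run of consecutive factors of $S$ or $\Theta^{\pm1}$ maps $B_r(R_2)$ into $B_r(3R_2/2)$ and is $2$-Lipschitz on $B_r(2R_2)$. By telescoping, the replacement changes each of these three maps by $O_L(N^d\tau^{\kappa L})$, provided this quantity is small.

Since $N$ is bounded by a fixed power of $1/\tau$, a fixed $L$ makes the change $O(\tau^{p+1})$. So (23) holds for the modified maps. It is the only property of $S$ and $\Theta^{\pm1}$ used in Section 6, so the error bound persists. The total cost is
$$O(N^d/\tau)=O\big(\varepsilon^{-d/(s-r)-1/p}\big).$$

**Lower bound.** Suppose an algorithm makes $n$ measurements on the input $u(0)=0$. By counting dimensions, there is $f\ne0$ annihilated by all of them, with spectrum in $K\le|k|_\infty\le2K$ and $K\sim(n+1)^{1/d}$. Normalize $\|f\|_{H^s}=c_0$, where $c_0$ is small depending on $R$ and $T$.

Iterating Proposition 7 shows that $f\in\mathcal U$. Put $g=\phi_H^Tf$ and $\nu=(r+s)/2$. Iterating the same proposition backwards in $H^\nu$, with $\rho<\nu$, gives
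$$\|g\|_{H^\nu}\gtrsim\|f\|_{H^\nu}\gtrsim K^{\nu-s}.$$
Since $\|g\|_{H^\nu}^2\le\|g\|_{H^r}\|g\|_{H^s}\le R\|g\|_{H^r}$, we get $\|g\|_{H^r}\gtrsim K^{r-s}$.

The algorithm returns the same output for $0$ and for $f$. Hence $2\varepsilon\ge\|g\|_{H^r}\gtrsim(n+1)^{-(s-r)/d}$, which is the lower bound. ∎

## References

1. Y. Alama Bronsard, *A symmetric low-regularity integrator for the nonlinear Schrödinger equation*, IMA J. Numer. Anal. 44 (2024).
2. D. Bambusi, E. Faou, B. Grébert, *Existence and stability of solitons for fully discrete approximations of the nonlinear Schrödinger equation*, arXiv:1203.6183.
3. J. Bernier, B. Grébert, T. Robert, *Dynamics of quintic nonlinear Schrödinger equations in $H^{2/5+}(\mathbb T)$*, hal-04090717.
4. J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I*, Geom. Funct. Anal. 3 (1993).
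5. J. Bourgain, *A remark on normal forms and the "I-method" for periodic NLS*, J. Anal. Math. 94 (2004).
6. J. Bourgain, C. Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015).
7. Y. Bruned, *Derivation of resonance-based schemes via normal forms*, arXiv:2511.07838.
8. Y. Bruned, K. Schratz, *Resonance-based schemes for dispersive equations via decorated trees*, Forum Math. Pi 10 (2022).
9. J. Cao, B. Li, Y. Lin, *A new second-order low-regularity integrator for the cubic nonlinear Schrödinger equation*, IMA J. Numer. Anal. 44 (2024).
10. J. Cao, B. Li, Y. Wu, F. Yao, *Resonance-preserving frequency-splitting method for the nonlinear Schrödinger equation below $H^1$*, arXiv:2612.08771.
11. E. Faou, B. Grébert, *Hamiltonian interpolation of splitting approximations for nonlinear PDEs*, Found. Comput. Math. 11 (2011).
12. E. Faou, G. Maierhofer, K. Schratz, *Fully discrete backward error analysis for the midpoint rule applied to the nonlinear Schrödinger equation*, arXiv:2505.03271.
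13. E. Faou, F. Nobile, C. Vuillot, *Sparse spectral approximations for computing polynomial functionals*, arXiv:1207.3728.
14. Y. Feng, G. Maierhofer, C. Wang, *Explicit symmetric low-regularity integrators for the nonlinear Schrödinger equation*, arXiv:2411.07720.
15. L. Gauckler, E. Hairer, C. Lubich, *Dynamics, numerical analysis, and some geometry*, arXiv:1710.03946.
16. L. Gauckler, C. Lubich, *Splitting integrators for nonlinear Schrödinger equations over long times*, Found. Comput. Math. 10 (2010).
17. J. Ginibre, Y. Tsutsumi, G. Velo, *On the Cauchy problem for the Zakharov system*, J. Funct. Anal. 151 (1997).
18. Z. Guo, S. Kwon, T. Oh, *Poincaré–Dulac normal form reduction for unconditional well-posedness of the periodic cubic NLS*, Comm. Math. Phys. 322 (2013).
19. E. Hairer, C. Lubich, G. Wanner, *Geometric Numerical Integration*, 2nd ed., Springer, 2006.
20. L. Ji, A. Ostermann, F. Rousset, K. Schratz, *Low regularity full error estimates for the cubic nonlinear Schrödinger equation*, SIAM J. Numer. Anal. 62 (2024).
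21. T. Jin, G. Maierhofer, *Mass- and energy-preserving low-regularity integrators for nonlinear Schrödinger equations*, arXiv:2611.29326.
22. S. Luo, B. Wang, Y. Wang, *An explicit third-order low-regularity integrator for the cubic nonlinear Schrödinger equation*, arXiv:2610.34918.
23. G. Maierhofer, K. Schratz, *Bridging the gap: symplecticity and low regularity in Runge–Kutta resonance-based schemes*, arXiv:2205.05024.
24. A. I. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).
25. A. Ostermann, K. Schratz, *Low regularity exponential-type integrators for semilinear Schrödinger equations*, Found. Comput. Math. 18 (2018).
26. Y. Wu, F. Yao, *A first-order Fourier integrator for the nonlinear Schrödinger equation on $\mathbb T$ without loss of regularity*, Math. Comp. 91 (2022).
27. H. Yoshida, *Construction of higher order symplectic integrators*, Phys. Lett. A 150 (1990).
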